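\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\epsilon}

\begin{document}

\begin{abstract}
For all $1<p<n$ and $2\le k\le n$ we find every positive weak solution of
$-\Delta_pu=|x|^{-1}u^{n(p-1)/(n-p)}$ on $\R^k\times\R^{n-k}$, with no assumption of finite energy, growth or symmetry. As a consequence we obtain the best constant and all extremals of the associated $L^p$ Hardy-Sobolev inequality. This includes the remaining case $k=2$ of a conjecture of Alvino, Ferone and Trombetti.
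\end{abstract}

\title[Entire solutions and Hardy-Sobolev extremals]{Classification of entire solutions and extremals for the $L^p$ Hardy-Sobolev inequality with a cylindrical weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We have two aims. The first is to list all non-negative entire solutions of a critical $p$-Laplace equation whose coefficient is singular on a subspace of $\Rn$. The second is to deduce from this list the sharp form of the corresponding Hardy-Sobolev inequality.

Throughout, $1<p<n$ and $2\le k\le n$. We write $z=(x,y)\in\R^k\times\R^{n-k}$, the variable $y$ being absent if $k=n$, and we put
\[
p'=\frac p{p-1},\qquad q=\frac{p(n-1)}{n-p},\qquad \alpha=\frac{n-p}{p},\qquad \beta=\frac{n-p}{p-1}.
\]
Let $D^{1,p}(\Rn)$ be the completion of $C_o^\infty(\Rn)$ in the norm $\|\nabla u\|_{L^p}$. The inequality in question belongs to a family with weights $|x|^{-s}$, and corresponds to $s=1$.

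\begin{thrm}[\cite{Ma}, \cite{BT}, \cite{GM}]\label{T:HS}
There is a smallest constant $K$ such that
\begin{equation}\label{HS}
\Bigl(\int_{\Rn}\frac{|u|^q}{|x|}\,dz\Bigr)^{1/q}\le K\Bigl(\int_{\Rn}|\nabla u|^p\,dz\Bigr)^{1/p},\qquad u\in D^{1,p}(\Rn),
\end{equation}
and equality holds for some $u\ne0$.
\end{thrm}

For $k=n$ see also \cite{GY}. The Euler-Lagrange equation of \eqref{HS} is
\begin{equation}\label{eq}
-\Delta_pu=-\dv(|\nabla u|^{p-2}\nabla u)=\frac{u^{q-1}}{|x|}\qquad\text{in }\Rn .
\end{equation}
By \eqref{HS} it makes sense in distributions for every non-negative $u\in W^{1,p}_\loc(\Rn)$. Our main result is the following.

\begin{thrm}\label{T:main}
Let $1<p<n$ and $2\le k\le n$, and let $u\in W^{1,p}_\loc(\Rn)$ be a non-negative weak solution of \eqref{eq}. Then either $u\equiv0$, or there are $\lambda>0$ and $y_o\in\R^{n-k}$ such that
\begin{equation}\label{bubble}
u(x,y)=\bigl[(k-1)\beta^{p-1}\bigr]^{\frac1{q-p}}\,\lambda^{\beta/p}\,\bigl((|x|+\lambda)^2+|y-y_o|^2\bigr)^{-\beta/2}.
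\end{equation}
All these functions are solutions.
\end{thrm}

\begin{thrm}\label{T:best}
For $1<p<n$ and $2\le k\le n$, equality holds in \eqref{HS} exactly for the constant multiples of the functions \eqref{bubble}, and
\begin{equation}\label{K}
K^{-p}=(k-1)\beta^{p-1}\left[\frac{2\pi^{n/2}\,\Gamma(\frac{k+\beta}2)}{\Gamma(\frac k2)\,\Gamma(\frac{n+\beta}2)}\,B(k-1,\beta+1)\right]^{\frac{p-1}{n-1}},
\end{equation}
where $B$ is the beta function.
\end{thrm}

For $p=2$ the extremals were found by Vassilev \cite{V} and by Mancini, Fabbri and Sandeep \cite{MFS}. The latter paper treats all finite energy solutions, and Cao and Li \cite{CL} removed the energy assumption. These works use tools, such as the Kelvin transform, which are not available for $p\neq2$. Alvino, Ferone and Trombetti \cite{AFT} conjectured that the functions \eqref{bubble} are extremals for every $p$. The closest earlier result is due to Lin and Ma \cite{LM}. For $3\le k\le n-1$ they classified the solutions which have finite energy and depend only on $|x|$ and $|y|$, and so proved the conjecture for these $k$. The case $k=2$ is stated as open in \cite{LM} and \cite{DFZ}. For $k=n$ the finite energy solutions are classified in \cite{Le}. Theorem \ref{T:main} removes the energy assumption, the symmetry assumption and the restriction on $k$.

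For the critical equation without a weight, the energy assumption was removed by Ou \cite{Ou} for $p>(n+1)/3$, and recently by Zhang \cite{Z} for all $p$. As in \cite{Z}, we first identify a blow-up limit and then return to the given solution. The maximum principle for a $P$-function and the Pohozaev identity, on which \cite{Z} rests, are not used here. Our argument is tied to the exponent $s=1$, and we make no claim for other weights $|x|^{-s}$.

The proof is arranged as follows. Section 2 contains the local estimates and a counting argument, Theorem \ref{T:count}. It shows that a measure which is controlled by certain cut-off errors must vanish along some sequence of rescalings, even if the errors do not tend to zero.

In Section 3 we apply this to the first variation of a continuous Steiner symmetrization, and obtain a limit of rescalings which is radial in $x$. The use of such symmetrizations for elliptic equations is due to Brock \cite{Br}. We need the version with unit speed from \cite{CHVY}.

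In Section 4 we apply the counting argument again, now to a divergence identity, and obtain a limit of the form \eqref{bubble}. The identity is that of Lin and Ma \cite{LM}, which descends from \cite{JL}, \cite{GV} and \cite{MFS}. We write it in a form that needs symmetry only in $x$ and allows $k=2$.

In Section 5 we show that an entire solution which is close to \eqref{bubble} on a large ball is itself of this form. For this we prove non-degeneracy under a one-sided growth condition. In the energy space, non-degeneracy was proved in \cite{CFMS} for $p=2$ and in \cite{DFZ} for $3\le k\le n-1$. Section 6 completes the proofs of Theorems \ref{T:main} and \ref{T:best}.

\section{Regularity and blow-up of weak solutions}

We write $\rho=|x|$, $\Sigma=\{x=0\}$, $B_R=B(0,R)$ and $\ba(\xi)=|\xi|^{p-2}\xi$. Since $k\ge2$, the set $\Rn\setminus\Sigma$ is connected, $\Sigma$ has zero $H^1$ capacity, $\rho^{-t}\in L^1_\loc$ for $t<2$, and
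\begin{equation}\label{morrey}
\int_{B(z,t)}\rho^{-1}\le C\min\{t^{n-1},\,t^n/|x|\}.
\end{equation}
The following known results will be used. The first four come with interior estimates.
\begin{enumerate}[(R1)]
\item If $u\ge0$, $-\Delta_pu=\mu\ge0$, and $\mu(B(z,t))\le Mt^{n-p+\eps}$ for small balls and some $\eps>0$, then $u$ is locally bounded and H\"older continuous \cite{KM}.
\item If $u\geq0$, $-\Delta_pu=bu^{p-1}$ and $\int_{B(z,t)}|b|\le Mt^{n-1}$ for small balls, then $u$ satisfies Harnack's inequality \cite[Chapter 3]{MZ}.
\item If $\Delta_pu$ is locally bounded, then $u\in C^{1,\sigma}_\loc$ \cite{D}, \cite{To}, and $\ba(\nabla u)\in H^1_\loc$ \cite{CM}.
\item If $\Delta_pu=\dv F$ with $F\in L^Q_\loc$, $p'\le Q<\infty$, then $\ba(\nabla u)\in L^Q_\loc$ \cite{KZ}.
\item If $p-1<r<\frac{np}{n-p}-1$, then $-\Delta_pu=u^r$ has no non-negative solution in $\Rn$ other than zero \cite{SZ}.
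\end{enumerate}

\begin{lemma}\label{L:cont}
A non-negative weak solution of \eqref{eq} is continuous, and is either positive or identically zero.
\end{lemma}

\begin{proof}
We use the Brezis-Kato argument. Let $\gamma\ge1$, let $\eta$ be a cut-off function, and put $f=\eta u\min\{u,M\}^{\gamma-1}$. Testing with $\eta^pu\min\{u,M\}^{p(\gamma-1)}$ gives
\[
\int|\nabla f|^p\le C_\gamma\int\rho^{-1}u^{q-p}f^p+C_\gamma\int|\nabla\eta|^pu^{p\gamma}.
\]
By H\"older's inequality and \eqref{HS}, the integral over $\{u>L\}$ in the first term can be absorbed if $L$ is large. Letting $M\to\infty$, we see that $u\in L^{p\gamma}_\loc(\rho^{-1}dz)$ implies $u\in L^{q\gamma}_\loc(\rho^{-1}dz)$. Hence $u\in L^Q_\loc(\rho^{-1}dz)$ for all finite $Q$. By \eqref{morrey}, the measure $\rho^{-1}u^{q-1}dz$ of a small ball of radius $t$ is locally at most $Ct^{(n-1)(1-1/Q)}$. Now apply (R1) with $Q$ large, and then (R2).
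\end{proof}

For a positive solution $u$ we define $v$ by
\[
u=c_ov^{-\alpha},\qquad c_o^{q-p}=(k-1)\alpha^{p-1}.
\]
Since $\Delta\rho=(k-1)/\rho$, equation \eqref{eq} becomes
\begin{equation}\label{eqv}
\dv W=ng,\qquad\text{where}\quad W=\ba(\nabla v)-\nabla\rho,\quad g=\frac{|\nabla v|^p}{p'v}.
\end{equation}
From now on a \emph{solution} is such a function $v$, and $u$ is always related to $v$ as above. The \emph{rescalings}
\[
v^{\mu,y_o}(z)=\mu^{-1}v\bigl(\mu z+(0,y_o)\bigr),\qquad\mu>0,\quad y_o\in\R^{n-k},
\]
are again solutions. Let $\cH(v)$ be the set of solutions which are locally uniform limits of rescalings of $v$. It is invariant under rescaling, and $\cH(\tilde v)\subset\cH(v)$ whenever $\tilde v\in\cH(v)$. Put
\begin{equation}\label{V}
w=\bigl((1+\rho)^2+|y|^2\bigr)^{1/2},\qquad V=\frac{w^{p'}}{p'}.
\end{equation}
Then $|\nabla w|=1$ and $\ba(\nabla V)=z+\nabla\rho$. Thus $W=z$ and $g=1$ for $V$, so $V$ is a solution. Its rescalings form a family $\cM$, which corresponds exactly to the functions \eqref{bubble}.

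\begin{lemma}\label{L:est}
Solutions have the following properties, with constants depending only on $n,p,k$ and $Q<\infty$.
\begin{enumerate}[a)]
\item If $v\ge r$ in $B(z,r)$, then
\[
\sup_{B(z,r/2)}v\le C\inf_{B(z,r/2)}v,\qquad r^{-n}\int_{B(z,r/2)}|\nabla v|^Q\le C\Bigl(\frac{v(z)}r\Bigr)^Q.
\]
\item If $v\le M$ in $B(\bar z,r)$, then $v(z)\le M\max\{1,|z-\bar z|/r\}^{p'}$ for all $z$.
\item $v\ge\rho/C$, $u\le C\rho^{-\alpha}$ and $|\nabla u|\le C\rho^{-n/p}$.
\item Let $v_j$ be solutions which are locally uniformly bounded away from zero, and bounded along a bounded sequence of points. Then a subsequence converges to a solution locally uniformly, in $C^1_\loc(\Rn\setminus\Sigma)$, and in $W^{1,Q}_\loc(\Rn)$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) By rescaling we may take $r=1$. Then $-\Delta_pu=bu^{p-1}$ with $0\le b\le C/\rho$, and (R2) gives the first estimate. In $B(z,3/4)$ the function $\tilde u=u/u(z)$ lies between two positive constants, and $0\le-\Delta_p\tilde u\le C/\rho$. Taking the gradient of the Newtonian potential and using \eqref{morrey}, we can write $\Delta_p\tilde u=\dv F$ there, with $|F|\le C(1+\log^+(1/\rho))$. Caccioppoli's inequality and (R4) give the second estimate.

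b) Compare the $p$-superharmonic function $u$ with a multiple of the $p$-harmonic function $|z-\bar z|^{-\beta}$ outside $B(\bar z,r)$, and note that $\beta=\alpha p'$.

c) We follow the doubling method of \cite{PQS}. If $f$ is positive and continuous on $\Rn$, $z\in\Rn$ and $L>0$, then there is $z^*$ with $f(z^*)\le f(z)$ such that
\begin{equation}\label{doubling}
f\ge\tfrac12f(z^*)\quad\text{in}\quad B(z^*,Lf(z^*))\subset B(z,2Lf(z)).
\end{equation}
Indeed, as long as the inequality fails, move to a point where it fails. Each move at least halves $f$, so all the balls stay in $B(z,2Lf(z))$ and the process stops.

If the bound for $u$ were false, rescaling would give solutions $u_j$ and points $z_j$ with $|x_j|=1$ and $u_j(z_j)\to\infty$. Apply \eqref{doubling} with $f=f_j=u_j^{-(q-p)/p}$ and $L=f_j(z_j)^{-1/2}$. By (R3), a subsequence of $u_j(z_j^*+f_j(z_j^*)z)/u_j(z_j^*)$ converges to a non-negative entire solution of $-\Delta_pu=u^{q-1}$ with $u(0)=1$. This contradicts (R5). The bound for $v$ is equivalent to that for $u$, and the gradient bound follows from (R3) in $B(z,|x|/2)$.

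d) Part a), applied along chains of small balls, bounds $v_j$ in $W^{1,Q}_\loc$ for every finite $Q$. Off $\Sigma$ we also have (R3). The assertion follows.
\end{proof}

\begin{lemma}\label{L:pick}
Let $v$ be a solution and let $z_j\in\Rn$. There are $0<\mu_j\le v(z_j)$ and $y_j\in\R^{n-k}$ such that a subsequence of $v^{\mu_j,y_j}$ converges to a solution $\tilde v\ge1/2$, and for every $R$ we have $B((0,y_j),R\mu_j)\subset B(z_j,2jv(z_j))$ when $j$ is large.
\end{lemma}

\begin{proof}
Apply \eqref{doubling} with $f=v$ and $L=j$. Write $z_j^*=(x_j^*,y_j)$ and put $\mu_j=v(z_j^*)$. By Lemma \ref{L:est} c), $|x_j^*|\le C\mu_j$. Thus $v^{\mu_j,y_j}$ equals $1$ at a point of $\overline{B_C}$ and is at least $1/2$ in $B_{j-C}$. Now use Lemma \ref{L:est} d).
\end{proof}

The cut-off errors in the next two sections will be controlled by
\[
\cE(R)=\int_{B_R}v^{-n}(1+|\nabla v|)^{2p-1}dz+\frac1R\int_{B_R}v^{1-n}(1+|\nabla v|)^{2p-2}dz.
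\]
We know of no good bound for $\cE(R)$ itself. The next theorem makes one unnecessary.

\begin{thrm}\label{T:count}
Let $v$ be a solution with $\inf v>0$, and let $\cD$ be a Borel measure on $\Rn$ such that
\begin{equation}\label{hyp}
R\,\cD(B_R)\le C\bigl(1+\cE(4R)\bigr),\qquad R\ge1.
\end{equation}
Then there are rescalings $v^{\mu_j,y_j}$ which converge to a solution $\tilde v\ge1/2$, and for which
\begin{equation}\label{vanish}
\mu_j\,\cD\bigl(B((0,y_j),R\mu_j)\bigr)\to0\qquad\text{for every }R>0.
\end{equation}
\end{thrm}

\begin{proof}
It suffices to find points $z_j$ with $v(z_j)\cD(B(z_j,2jv(z_j)))<1/j$, since Lemma \ref{L:pick} then gives the conclusion. If this is impossible, there are $L,c>0$ such that
\begin{equation}\label{lower}
v(z)\,\cD\bigl(B(z,Lv(z))\bigr)\ge c\qquad\text{for all }z\in\Rn.
\end{equation}
The constants below may depend on $v,\cD,L$ and $c$. Define
\[
\ell(z)=\min_{\bar z\in\Rn}\bigl(v(\bar z)+|z-\bar z|\bigr).
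\]
This function is $1$-Lipschitz, $\inf v\le\ell\le v$, and $\ell(z)\le v(0)+|z|$.

Fix $z$, and write $\ell=\ell(z)$ and $\varphi=v(z)/\ell\ge1$. Since $v\ge\ell/2$ in $B(z,\ell/2)$, Lemma \ref{L:est} a) gives
\begin{equation}\label{whitney}
\int_{B(z,\ell/4)}\Bigl(v^{-n}(1+|\nabla v|)^{2p-1}+\ell^{-1}v^{1-n}(1+|\nabla v|)^{2p-2}\Bigr)\le C\varphi^{2p-1-n}.
\end{equation}
Let $\bar z$ be a point at which the minimum defining $\ell(z)$ is attained, and put $\mu=v(\bar z)\le\ell$. We have $\ell(\bar z)\ge\ell-|z-\bar z|=\mu$. Hence $v\ge\mu/2$ in $B(\bar z,\mu/2)$, and so $v\le C\mu$ in $B(\bar z,\mu/4)$. By Lemma \ref{L:est} b), $v(z)\le C\mu(\ell/\mu)^{p'}$. Therefore
\begin{equation}\label{theta}
\varphi^{2p-1-n}\le C\Bigl(\frac\ell\mu\Bigr)^\theta,\qquad\theta=\max\Bigl\{0,\frac{2p-1-n}{p-1}\Bigr\}<1,
\end{equation}
where $\theta<1$ because $p<n$. On the other hand, \eqref{lower} at $\bar z$ gives
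\begin{equation}\label{t}
t(z):=\ell\,\cD\bigl(B(z,(L+1)\ell)\bigr)\ge c\,\ell/\mu\ge c .
\end{equation}

Let $R\ge1+v(0)$. By Vitali's lemma we cover $B_{4R}$ by balls $B(z_i,\ell_i/4)$, where $z_i\in B_{4R}$ and $\ell_i=\ell(z_i)\le5R$, so that the balls $B(z_i,\ell_i/20)$ are disjoint. Put $N(R)=R\,\cD(B_R)$. There are at most $CR^n$ balls, and $\ell/\mu\le CR$ for each of them. So \eqref{hyp}, \eqref{whitney} and \eqref{theta} give $N(R)\le CR^{n+1}$. Using \eqref{t} as well, we get
\[
N(R)\le C+C\sum_it(z_i)^\theta .
\]
The balls $B(z_i,(L+1)\ell_i)$ lie in $B_{\Lambda R}$, where $\Lambda=5L+9$. Those with $\ell_i$ in a given dyadic range have bounded overlap. Let $0<\eps<1$. Since $t^\theta\le Ct$ for $t\ge c$, summing over the dyadic ranges gives
\[
\sum_{\ell_i\le\eps R}t(z_i)^\theta\le C\eps R\,\cD(B_{\Lambda R})\le C\eps N(\Lambda R).
\]
There are at most $C\eps^{-n}$ other indices, and $t(z_i)\le CN(\Lambda R)$ for each. Thus
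\[
N(R)\le C+C\eps N(\Lambda R)+C\eps^{-n}N(\Lambda R)^\theta .
\]
By \eqref{lower} we have $\cD\ne0$, so $N(R)\to\infty$. As $\theta<1$ and $\eps$ is arbitrary, it follows that $N(R)/N(\Lambda R)\to0$. This is incompatible with $N(R)\le CR^{n+1}$.
\end{proof}

\section{Symmetry of a limit solution}

In this section we produce a limit of rescalings which is \emph{radial in $x$}, that is, which depends only on $|x|$ and $y$.

\begin{thrm}\label{T:sym}
If $v$ is a solution with $\inf v>0$, then $\cH(v)$ contains a solution $\tilde v\ge1/2$ which is radial in $x$.
\end{thrm}

\begin{proof}
Fix a unit vector $e\in\R^k$. Write $z=(\tau,z')$, where $\tau=x\cdot e$ and $z'=(x',y)\in e^\perp$, and put $\omega=1/\rho$. If $x'\ne0$, then $u(\cdot,z')$ is $C^1$ and tends to zero at infinity, by Lemma \ref{L:est} c). So for almost every $t>0$ the set $\{u(\cdot,z')\ge t\}$ has finitely many components $[a,b]$. Define a measure by
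\[
\cD_e(G)=\int_{e^\perp}\int_0^\infty t^{q-1}\sum_{[a,b]:\,(b,z')\in G}|\omega(a,z')-\omega(b,z')|\,dt\,dz',
\]
and let $\cD$ be the average of $\cD_e$ over $e\in\mathbb S^{k-1}$.

We verify \eqref{hyp}. Let $\eta=\eta(z')\geq0$ be a cut-off function which equals $1$ for $|z'|\le R$, vanishes for $|z'|\ge2R$, and satisfies $|\nabla\eta|\le C/R$. Let $u_h$ be given by Lemma \ref{L:steiner} below. By Lemma \ref{L:est} c),
\begin{equation}\label{slab}
\int_{|z'|<2R}|\nabla u|^p\le\int_{B_{4R}}|\nabla u|^p+CR^{n-1}\int_R^\infty\tau^{-n}d\tau\le C\bigl(1+\cE(4R)\bigr).
\end{equation}
By parts i) and ii) of Lemma \ref{L:steiner}, the bounded function $\eta(u_h-u)$ lies in $W^{1,p}(\Rn)$. It is an admissible test function in \eqref{eq}, as one sees by a cut-off in $\tau$. By convexity,
\[
p\,\ba(\nabla u)\cdot\nabla(u_h-u)\le|\nabla u_h|^p-|\nabla u|^p.
\]
Using ii), and then i) with H\"older's inequality on each line, we obtain
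\begin{equation}\label{firstvar}
\int\eta\,\omega u^{q-1}(u_h-u)\le\int|u_h-u||\nabla u|^{p-1}|\nabla\eta|\le2h\int|\nabla\eta||\nabla u|^p .
\end{equation}
We have $\omega\in L^{3/2}_\loc$ and $\nabla u\in L^3_\loc$, and $\nabla u$ decays in $\tau$. So i) also gives $\int\eta\,\omega|u_h-u|=O(h)$. Since $u$ is bounded and $u_h\to u$ uniformly, the left-hand side of \eqref{firstvar} equals
\[
\frac1q\int\eta\,\omega(u_h^q-u^q)+o(h).
\]
Divide by $h$, and use iii) and Fatou's lemma. We get $\int\eta\,d\cD_e\le2\int|\nabla\eta||\nabla u|^p$. Together with \eqref{slab}, this proves \eqref{hyp}.

Let $v_j=v^{\mu_j,y_j}\to\tilde v$ be given by Theorem \ref{T:count}. Since $\alpha q=n-1$, the left-hand side of \eqref{vanish} is the mass of $B_R$ for the measure $\cD$ built from $v_j$. Pass to a subsequence. Then, for almost every $(e,z',t)$ and every $R$, the sum of $|\omega(a,z')-\omega(b,z')|$ over the components of $\{u_j(\cdot,z')\ge t\}$ with $(b,z')\in B_R$ tends to zero. We may also assume that $x'\neq0$ and that $t$ is a regular value of $\tilde u(\cdot,z')$. By the $C^1$ convergence on this line, each component $[a,b]$ of $\{\tilde u(\cdot,z')\ge t\}$ is a limit of components of $\{u_j(\cdot,z')\ge t\}$. Hence $\omega(a,z')=\omega(b,z')$, that is, $a=-b$. So $\tilde u$ is even in $x\cdot e$ for almost every $e$, and by continuity for every $e$. Thus $\tilde v$ is radial in $x$.
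\end{proof}

It remains to construct $u_h$. We include the details because we need the P\'olya-Szeg\H o inequality on each line. For the relation between that inequality and the smoothing property \eqref{smooth}, see \cite{BGGK}.

\begin{lemma}\label{L:steiner}
Let $u$ be a bounded positive solution of \eqref{eq}, and fix $e$. There are bounded functions $u_h\in W^{1,p}_\loc(\Rn)$, $0<h\le1$, which converge uniformly to $u$ as $h\to0$ and have the following properties for almost every $z'$.
\begin{enumerate}[i)]
\item $|u_h-u|(\tau,z')\le\int_{-h}^h|u_\tau(\tau+s,z')|\,ds$.
\item $\int_\R|\nabla u_h|^pd\tau\le\int_\R|\nabla u|^pd\tau$.
\item $\int_\R\omega(u_h^q-u^q)\,d\tau\ge0$, and
\[
\liminf_{h\to0}\frac1{qh}\int_\R\omega(u_h^q-u^q)\,d\tau\ge\int_0^\infty t^{q-1}\sum_{[a,b]}|\omega(a,z')-\omega(b,z')|\,dt,
\]
where the sum runs over the components of $\{u(\cdot,z')\ge t\}$.
\end{enumerate}
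\end{lemma}

\begin{proof}
Let $S\subset\R$ be a finite union of compact intervals, possibly degenerate. Move each component rigidly with velocity $-\operatorname{sgn}m$, where $m$ is its midpoint and $\operatorname{sgn}0=0$. When components meet, treat their union as one component. The velocities change only finitely many times. Let $S^h$ be the set at time $h$. Then $|S^h|=|S|$. Since endpoints move with speed at most one and no gaps are created,
\begin{equation}\label{speed}
\{\tau:[\tau-h,\tau+h]\subset S\}\subset S^h\subset S+[-h,h].
\end{equation}
Moreover, for $r\ge0$,
\begin{equation}\label{smooth}
S_1+[-r,r]\subset S_2\quad\Longrightarrow\quad S_1^h+[-r,r]\subset S_2^h .
\end{equation}
Indeed, suppose that the inclusion holds at some time. Let $I$ be a component of the first set, and let $J\supset I+[-r,r]$ be a component of the second. If $I+[-r,r]$ and $J$ share their right endpoint, then the midpoint of $I$ is at least that of $J$, so the velocity of $I$ is at most that of $J$. The left endpoints behave symmetrically. Thus the inclusion persists for a short time. It is also preserved under limits in $h$, which proves \eqref{smooth}.

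Let $f$ be a positive Lipschitz function on $\R$ which tends to zero at infinity. Almost every level set $\{f=t\}$ is finite, so we can define
\[
Tf=\int_0^\infty\mathbf 1_{\{f\ge t\}^h}\,dt .
\]
The sets in this formula are nested, by \eqref{smooth} with $r=0$. Applying \eqref{smooth} to level sets shows that, for $c\ge0$,
\begin{multline}\label{order}
f_1(\tau+s)\le f_2(\tau)+c\ \text{ for all }\tau\in\R,\ |s|\le r\\
\Longrightarrow\quad Tf_1(\tau+s)\le Tf_2(\tau)+c\ \text{ for all }\tau\in\R,\ |s|\le r.
\end{multline}
We also have $|S_2^h\setminus S_1^h|\le|S_2|-|(S_1\cap S_2)^h|=|S_2\setminus S_1|$. For $f_1\le f_2$,
\[
\int_\R(f_2-f_1)^p=p(p-1)\iint_{0<s<t}(t-s)^{p-2}\,\bigl|\{f_2\ge t\}\setminus\{f_1\ge s\}\bigr|\,ds\,dt,
\]
and therefore
\begin{equation}\label{contract}
\int_\R(Tf_2-Tf_1)^p\le\int_\R(f_2-f_1)^p .
\end{equation}

For $x'\ne0$ put $u_h(\cdot,z')=T(u(\cdot,z'))$. The function $u$ is uniformly continuous by (R1), and it is Lipschitz in a tube around each line with $x'\ne0$. By \eqref{order}, $u_h$ inherits both properties. In particular it extends continuously to $\Rn$. Property i) and the uniform convergence follow from \eqref{speed}.

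For a function $f$ on $\Rn$ let $f^{(r)}(z)=\max_{|\bar z-z|\le r}f(\bar z)$. On a line with $|x'|>2r$, \eqref{order} gives $u_h^{(r)}\le T(u^{(r)})$. Hence, by \eqref{contract},
\[
\int_\R\bigl(u_h^{(r)}-u_h\bigr)^pd\tau\le\int_\R\bigl(u^{(r)}-u\bigr)^pd\tau .
\]
Divide by $r^p$ and let $r\to0$. On the left we use Rademacher's theorem and Fatou's lemma. On the right we use dominated convergence, which is justified by Lemma \ref{L:est} c). This proves ii). Since $u_h$ is continuous, is locally Lipschitz off the subspace $\{x'=0\}$, and has gradient in $L^p_\loc$, it belongs to $W^{1,p}_\loc(\Rn)$.

Finally, $\omega(\cdot,z')$ is smooth, even and decreasing in $|\tau|$. So $\int_{S^h}\omega\,d\tau$ is non-decreasing in $h$, and its derivative at $h=0$ is $\sum|\omega(a,z')-\omega(b,z')|$, summed over the components of $S$. The layer cake formula and Fatou's lemma give iii).
\end{proof}

\section{A divergence identity for solutions which are radial in $x$}

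We begin with two pointwise facts, which do not use the equation. Let $v>0$ be radial in $x$ and smooth near a point of $\Rn\setminus\Sigma$ at which $\nabla v\ne0$. Define $W$ and $g$ as in \eqref{eqv}, and put
\[
E=DW-gI,\qquad A=D\ba(\nabla v)=|\nabla v|^{p-2}\Bigl(I+(p-2)\frac{\nabla v\otimes\nabla v}{|\nabla v|^2}\Bigr),
\]
where $(DW)^i_j=\partial_jW^i$. By the symmetry, $D^2\rho\,\nabla v=0$, so $D^2\rho$ commutes with $A$. Since $E=AD^2v-D^2\rho-gI$ and $vg=|\ba(\nabla v)|^{p'}/p'$, we find that
\begin{equation}\label{alg}
v\nabla g=E^T\nabla v,\qquad EA\ \text{ is symmetric.}
\end{equation}
If $EA$ is symmetric, then so is $A^{-1/2}EA^{1/2}$. The ratio of the eigenvalues of $A$ depends only on $p$, and hence
\begin{equation}\label{coercive}
\tr(E^2)=|A^{-1/2}EA^{1/2}|^2\ge c_p|E|^2,\qquad c_p>0.
\end{equation}

\begin{thrm}\label{T:obata}
If $v$ is a solution which is radial in $x$, and $\inf v>0$, then $V\in\cH(v)$.
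\end{thrm}

\begin{proof}
By (R3), $W$ and $g$ are locally bounded and belong to $H^1_\loc(\Rn\setminus\Sigma)$. Since $\dv\ba(\nabla v)>0$, the set $\{\nabla v=0\}$ has measure zero. Off this set and $\Sigma$, the function $v$ is smooth. So \eqref{alg} and \eqref{coercive} hold almost everywhere.

By \eqref{eqv} we have $\tr E=0$, and $\partial_iE^i_j=(n-1)\partial_jg$ in distributions. Combining this with \eqref{alg}, we obtain
\begin{equation}\label{divfree}
\partial_i\bigl(v^{1-n}E^i_j\bigr)=0\qquad\text{in }\Rn\setminus\Sigma,\quad j=1,\dots,n.
\end{equation}
Let $\phi\in C_o^\infty(\Rn\setminus\Sigma)$. Testing \eqref{divfree} with $\phi W^j$ gives
\[
\int\phi\,v^{1-n}\tr(E^2)=-\int v^{1-n}\nabla\phi\cdot EW.
\]
By \eqref{eqv} again,
\[
v^{1-n}(EW)^i=\partial_j\bigl(v^{1-n}W^iW^j\bigr)-v^{1-n}bW^i,\qquad b=(n+1)g-(n-1)\frac{W\cdot\nabla v}v.
\]
A second integration by parts yields
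\begin{equation}\label{identity}
\int\phi\,v^{1-n}\tr(E^2)=\int v^{1-n}\bigl(D^2\phi(W,W)+b\,W\cdot\nabla\phi\bigr).
\end{equation}

Next we remove the restriction on the support of $\phi$. When $k=2$ we shall use the sign of the second derivative of the cut-off. Let $\sigma$ be smooth and concave, with $\sigma(t)=t$ for $t\le1/2$ and $\sigma(t)=1$ for $t\ge2$. Let $0\le\chi\le1$ be smooth, with $\chi(t)=0$ for $t\le1$ and $\chi(t)=1$ for $t\ge2$. For small $\eps$, the function $\zeta_\eps(\rho)=\chi(\rho/\eps^2)\sigma(\rho/\eps)$ vanishes near $0$, equals $1$ for $\rho\ge2\eps$, and satisfies
\[
|\zeta_\eps'|\le C\rho^{-1},\qquad\zeta_\eps''\le C\rho^{-3/2}.
\]
By the symmetry, $D^2\zeta_\eps(W,W)=\zeta_\eps''\,(W\cdot\nabla\rho)^2$.

Take $\phi=\eta\zeta_\eps$ in \eqref{identity}, where $\eta\ge0$ is a standard cut-off function between $B_R$ and $B_{2R}$. For fixed $R$, the terms which contain derivatives of $\zeta_\eps$ are bounded above by
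\[
C\int_{B_{2R}\cap\{\rho<2\eps\}}\rho^{-3/2}(1+|\nabla v|)^{2p}.
\]
This tends to zero with $\eps$, because $\nabla v\in L^Q_\loc$ for all finite $Q$. We also have
\[
|W|\le C(1+|\nabla v|)^{p-1},\qquad|b||W|\le Cv^{-1}(1+|\nabla v|)^{2p-1}.
\]
So \eqref{coercive} and Fatou's lemma give
\[
\int_{B_R}v^{1-n}|E|^2\le\frac CR\,\cE(4R).
\]

Apply Theorem \ref{T:count} to $d\cD=v^{1-n}|E|^2dz$. We get rescalings $v_j\to\tilde v$, and \eqref{vanish} says that the corresponding matrices satisfy $\int_{B_R}v_j^{1-n}|E_j|^2\to0$ for every $R$. The limit $\tilde v$ is radial in $x$. By the $C^1$ convergence off $\Sigma$, it satisfies $DW=gI$ there. By \eqref{alg}, $g$ is constant, and it is positive since $\nabla\tilde v\ne0$ almost everywhere. By the symmetry, $W=g\,(z-(0,y_o))$ for some $y_o$. Hence
\[
\tilde v=\frac{|W+\nabla\rho|^{p'}}{p'g}=g^{-1}V\bigl(g(z-(0,y_o))\bigr),
\]
which is a rescaling of $V$.
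\end{proof}

\section{Solutions close to an explicit solution}

We now show that $V$ cannot be approximated by solutions outside $\cM$. Nothing is assumed about the approximating solutions at infinity.

\begin{thrm}\label{T:isolated}
If $v_j$ are solutions and $v_j\to V$ locally uniformly, then $v_j\in\cM$ for all large $j$.
\end{thrm}

In this section $A=D\ba(\nabla V)$. The linearization of \eqref{eqv} at $V$ is
\begin{equation}\label{lin}
\dv(A\nabla\psi)=\frac nV\bigl(\nabla V\cdot A\nabla\psi-\psi\bigr),
\end{equation}
or equivalently
\[
\cL\psi:=\dv(V^{-n}A\nabla\psi)+nV^{-n-1}\psi=0.
\]
The tangent space of $\cM$ at $V$ is spanned by the locally Lipschitz solutions
\[
Z_0=z\cdot\nabla V-V=w^{p'}\Bigl(\frac1p-\frac{1+\rho}{w^2}\Bigr),\qquad Z_i=\partial_{y_i}V,\quad1\le i\le n-k.
\]

We shall use Trudinger's estimates for non-uniformly elliptic equations \cite{Tr1}, \cite{Tr2} in the following form. Let $\mathcal A$ be a symmetric matrix field whose eigenvalues are comparable to a function $m>0$. Suppose that $m$, $1/m$, $b$ and $c$ belong to $L^Q(B_R)$, where $Q=Q(n)$ is large, and let $r<R$. Then every solution $\phi\in W^{1,Q}(B_R)$ of $\dv(\mathcal A\nabla\phi)=b\cdot\nabla\phi+c\phi$ satisfies
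\begin{equation}\label{trud}
\sup_{B_r}|\phi|\le C\|\phi\|_{L^2(B_R)},\qquad\text{and}\qquad\sup_{B_r}\phi\le C\inf_{B_r}\phi\quad\text{if }\phi\ge0.
\end{equation}
Here $C$ depends only on $n,r,R$, the comparability constants and bounds for these norms.

\begin{proof}[Proof of Theorem \ref{T:isolated}]
Let $V_j\in\cM$ minimize the distance to $v_j$ in $L^2(B_{6n})$ among the rescalings of $V$ whose parameters lie in a fixed compact neighborhood of $(1,0)$. The parameters of $V_j$ tend to $(1,0)$. So for large $j$ the difference $\phi_j=v_j-V_j$ is orthogonal in $L^2(B_{6n})$ to the tangent space of $\cM$ at $V_j$. Subtracting the equations for $v_j$ and $V_j$, and using $|\nabla V_j|^p=p'g_jV_j$ with a constant $g_j\to1$, we get
\begin{equation}\label{diff}
\dv(A_j\nabla\phi_j)=\frac n{v_j}\bigl(b_j\cdot\nabla\phi_j-g_j\phi_j\bigr),
\end{equation}
where
\[
A_j=\int_0^1D\ba(\nabla V_j+t\nabla\phi_j)\,dt,\qquad b_j=(p-1)\int_0^1\ba(\nabla V_j+t\nabla\phi_j)\,dt .
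\]
The eigenvalues of $A_j$ are comparable to $m_j=(|\nabla V_j|+|\nabla v_j|)^{p-2}$, and $|\nabla V_j|\ge1$. By Lemma \ref{L:est}, the functions $m_j$, $1/m_j$ and $b_j$ are bounded in $L^Q_\loc$ for every finite $Q$. Thus \eqref{trud} applies with constants independent of $j$. Moreover, $A_j\to A$ and $b_j\to(p-1)\ba(\nabla V)=A\nabla V$, locally uniformly off $\Sigma$ and in every $L^Q_\loc(\Rn)$.

Put $\eps_j=\|\phi_j\|_{L^2(B_{6n})}$. By \eqref{trud}, $|\phi_j|\le C\eps_j$ in $B_{5n}$. Apply Lemma \ref{L:exterior} below, after the rescaling which takes $V_j$ to $V$. It gives $v_j\le(1+C\eps_j)^2V_j$ everywhere, so that
\begin{equation}\label{oneside}
\phi_j\le C\eps_jV_j\qquad\text{in }\Rn .
\end{equation}
If $\eps_j=0$, then $-\phi_j$ is a non-negative solution of \eqref{diff} which vanishes on a ball. By \eqref{trud} it vanishes identically, and $v_j\in\cM$.

Suppose that $\eps_j>0$ along a subsequence, and put $\psi_j=\phi_j/\eps_j$. Fix $R$. By \eqref{oneside} there is a constant $M$ such that $\Psi_j=M-\psi_j\ge\max\{1,|\psi_j|\}$ in $B_{2R}$. The function $\Psi_j$ solves \eqref{diff} with its zeroth order coefficient multiplied by $-\psi_j/\Psi_j$, which is at most one in absolute value. Since $\Psi_j(0)$ is bounded, Harnack's inequality bounds $\Psi_j$ in $B_R$. So $\psi_j$ is locally uniformly bounded.

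Caccioppoli's inequality now bounds $m_j|\nabla\psi_j|^2$ in $L^1_\loc$, and hence $\nabla\psi_j$ in $L^{3/2}_\loc$. A subsequence of $\psi_j$ converges to some $\psi$, weakly in $W^{1,3/2}_\loc$ and strongly in $L^2_\loc$. By lower semicontinuity on compact subsets of $\Rn\setminus\Sigma$, we have $\psi\in H^1_\loc(\Rn)$. The limit solves \eqref{lin} in $\Rn$ and satisfies $\psi\le CV$. It has norm one in $L^2(B_{6n})$, and it is orthogonal there to $Z_0,\dots,Z_{n-k}$. This contradicts Proposition \ref{P:kernel} below.
\end{proof}

Two results were used in this proof. The first carries a one-sided bound from a sphere to its whole exterior.

\begin{lemma}\label{L:exterior}
Let $v$ be a solution, and suppose that $v\le\theta V$ on $\partial B_{4n}$ for some $\theta\ge1$. Then $v\le\theta^2V$ outside $B_{4n}$.
\end{lemma}

\begin{proof}
Let $U=c_oV^{-\alpha}=C_ow^{-\beta}$ and $\vartheta=\theta^{-\alpha}\le1$, so that $u\ge\vartheta U$ on $\partial B_{4n}$. Put
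\[
\kappa=\min\Bigl\{1,\inf_{|z|\ge4n}u/U\Bigr\}.
\]
By Lemma \ref{L:est} b), $\kappa>0$. We must show that $\kappa\ge\vartheta^2$.

For $0<\lambda\le1$ let $w_\lambda=((\lambda+\rho)^2+|y|^2)^{1/2}$ and $\Phi_\lambda=C_ow_\lambda^{-\beta}$. Since $\lambda^{\beta/p}\Phi_\lambda$ solves \eqref{eq}, we have
\[
-\Delta_p\Phi_\lambda=\lambda\rho^{-1}\Phi_\lambda^{q-1}.
\]
For $|z|\ge4n$,
\[
1\le\frac w{w_\lambda}\le1+\frac{1-\lambda}{4n}\le\lambda^{-1/(4n)}.
\]
Choose $\lambda=\kappa^{2(q-1)}=\kappa^{2n/\beta}$. Then $U\le\Phi_\lambda\le\kappa^{-1/2}U$ outside $B_{4n}$. The function $\Psi=\vartheta\kappa^{1/2}\Phi_\lambda$ therefore satisfies $\Psi\le u$ on $\partial B_{4n}$, and outside $B_{4n}$,
\[
-\Delta_p\Psi\le\lambda\rho^{-1}(\kappa^{-1/2}U)^{q-1}\le\rho^{-1}(\kappa U)^{q-1}\le-\Delta_pu .
\]
As $\Psi\to0$ at infinity, the weak comparison principle gives $u\ge\Psi\ge\vartheta\kappa^{1/2}U$ outside $B_{4n}$. Hence $\kappa\ge\vartheta\kappa^{1/2}$.
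\end{proof}

The second result describes the kernel of $\cL$.

\begin{prop}\label{P:kernel}
Let $\psi\in H^1_\loc(\Rn)$ be a weak solution of $\cL\psi=0$ with $\psi\le CV$. Then $\psi$ is a linear combination of $Z_0,\dots,Z_{n-k}$.
\end{prop}

\begin{proof}
The eigenvalues of $A$ are comparable to $w^{2-p'}$. So $\cL$ is locally uniformly elliptic, and $\psi$ is continuous. On the annuli $|z|\sim R\geq1$, the inequalities of Harnack and Caccioppoli hold for $\cL$ in scale invariant form. We denote by $\eta_R$ a radial cut-off function between $B_R$ and $B_{2R}$, and we note that $n-(n-1)p'=-\beta<0$.

\emph{Step 1: $|\psi|\le CV$.} Choose $R_o$ and $M$ so that, for $|z|\geq R_o$, the function $Z_0$ is comparable to $V$ and $\chi=MZ_0-\psi$ is positive. It suffices to show that $\sigma=\chi/Z_0$ is bounded there. The field
\[
J=V^{-n}A(Z_0\nabla\chi-\chi\nabla Z_0)
\]
is divergence free in $\Rn$, and it equals $V^{-n}Z_0^2A\nabla\sigma$ outside $B_{R_o}$. Fix $t>\max_{|z|=R_o}\sigma$. If $\sigma$ is unbounded, then Harnack's inequality gives $R>R_o$ with $\min_{|z|=R}\sigma>t+1$. Let $\eta=\min\{1,(t+1-\sigma)^+\}$ for $R_o<|z|<R$, extended by $1$ inside and by $0$ outside. Then
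\[
0=\int J\cdot\nabla\eta=-\int_{R_o<|z|<R}V^{-n}Z_0^2\,A\nabla\eta\cdot\nabla\eta ,
\]
which is impossible since $\eta$ is not constant.

\emph{Step 2: $\psi$ is radial in $x$.} Let $e\in\R^k$ be a unit vector, and let $H=\{x\cdot e>0\}$. The function $\Theta=\partial_eV$ is smooth and positive in $H$. Differentiating \eqref{eqv} gives
\[
\cL\Theta=(k-1)V^{-n}\partial_e(\rho^{-1})<0\qquad\text{in }H.
\]
For $\phi\in C_o^\infty(H)$, multiplying by $\phi^2/\Theta$ and completing the square, we get
\[
\int_H\frac{-\cL\Theta}{\Theta}\,\phi^2\le\int_H\bigl(V^{-n}A\nabla\phi\cdot\nabla\phi-nV^{-n-1}\phi^2\bigr).
\]
By Fatou's lemma this extends to all $\phi\in H^1_0(H)$ with bounded support. The part $\psi_e$ of $\psi$ which is odd in $x\cdot e$ also solves $\cL\psi_e=0$. For $\phi=\eta_R\psi_e$ the right-hand side above therefore equals
\[
\int_HV^{-n}\psi_e^2\,A\nabla\eta_R\cdot\nabla\eta_R,
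\]
which is $O(R^{-\beta})$ by Step 1. Hence $\psi_e=0$ for every $e$.

\emph{Step 3: $Y=A\nabla\psi$ belongs to $H^1_\loc(\Rn)$.} The coefficients of $\cL$ are locally Lipschitz in $y$, uniformly up to $\Sigma$. So difference quotients give $\nabla_y\psi\in H^1_\loc$, and hence $\nabla_yY\in L^2_\loc$. By \eqref{lin},
\[
\dv Y=n\gamma,\qquad\text{where}\quad\gamma=(\nabla V\cdot Y-\psi)/V\in L^2_\loc .
\]
By Step 2 we can write $Y=(Y_\rho\,x/\rho,\,Y_y)$ with $Y_\rho$ radial in $x$. As a field on $\R^k$, $Y_\rho\,x/\rho$ is curl free, and its divergence $n\gamma-\dv_yY_y$ is in $L^2_\loc(\Rn)$. Hence this field belongs to $H^1_\loc(\Rn)$, and so does $Y_\rho$. Finally, solving for $\partial_\rho\psi$ expresses $Y_y$ as a linear combination of $Y_\rho$ and $\nabla_y\psi$, with coefficients which are smooth in $(\rho,y)$ up to $\rho=0$. Thus $Y_y\in H^1_\loc$ as well.

\emph{Step 4: conclusion.} Off $\Sigma$ the function $\psi$ is smooth, and \eqref{alg} holds for $v=V+t\psi$ when $t$ is small. At $t=0$ we have $E=0$ and $g=1$, and the $t$-derivatives of $g$ and $E$ are $\gamma$ and $F=DY-\gamma I$. Differentiating \eqref{alg} therefore shows that
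\[
V\nabla\gamma=F^T\nabla V,\qquad FA\ \text{ is symmetric}.
\]
Also $\tr F=0$. Exactly as in \eqref{coercive} and \eqref{divfree}, we get $\tr(F^2)\ge c_p|F|^2$ and $\partial_i(V^{1-n}F^i_j)=0$ off $\Sigma$. Since $F\in L^2_\loc(\Rn)$ and $\Sigma$ has zero capacity, we may test the last equation with $\eta_R^2Y^j$. After the Cauchy-Schwarz inequality this gives
\[
\int\eta_R^2V^{1-n}|F|^2\le\frac C{R^2}\int_{B_{2R}\setminus B_R}V^{1-n}|Y|^2 .
\]
By Step 1 and Caccioppoli's inequality, the mean value of $|Y|^2$ on this annulus is $O(R^2)$. So the right-hand side is $O(R^{-\beta})$, and $F=0$.

It follows that $\gamma$ is constant and, by the symmetry, that $Y=\gamma z+(0,c)$ for some $c\in\R^{n-k}$. Differentiating $\ba(\nabla V)=z+\nabla\rho$ shows that $A\nabla Z_0=z$, and that $A\nabla Z_i$ is the unit vector in the direction $y_i$. Thus $\psi-\gamma Z_0-\sum c_iZ_i$ is constant. The only constant solution of \eqref{lin} is zero.
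\end{proof}

\section{The classification and the best constant}

\begin{proof}[Proof of Theorem \ref{T:main}]
We saw after \eqref{V} that the functions \eqref{bubble} are solutions. Conversely, let $u\not\equiv0$ be a non-negative solution. By Lemma \ref{L:cont} it is positive, and so it defines a solution $v$ of \eqref{eqv}. Lemma \ref{L:pick} gives $v_1\in\cH(v)$ with $v_1\ge1/2$. Theorem \ref{T:sym} gives $v_2\in\cH(v_1)$ which is radial in $x$ and satisfies $v_2\ge1/2$. By Theorem \ref{T:obata},
\[
V\in\cH(v_2)\subset\cH(v).
\]
So some sequence of rescalings of $v$ converges to $V$. By Theorem \ref{T:isolated}, one of these rescalings belongs to $\cM$. Hence $v\in\cM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:best}]
Let $f\ne0$ be an extremal, which exists by Theorem \ref{T:HS}. Then $|f|$ is an extremal too, so a positive multiple of $|f|$ solves \eqref{eq}. By Theorem \ref{T:main} this multiple has the form \eqref{bubble}. In particular $|f|$ is locally bounded away from zero, so $f$ has constant sign. Conversely, the quotient in \eqref{HS} is invariant under dilations and under translations in $y$. Hence all the functions \eqref{bubble} are extremals.

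To compute $K$, take $U=C_ow^{-\beta}$, where $C_o^{q-p}=(k-1)\beta^{p-1}$. Testing \eqref{eq} with $U$ and using $\beta q=n+\beta$, we get
\[
\int|\nabla U|^p=\int\rho^{-1}U^q=C_o^q\,I,\qquad I=\int_{\Rn}\rho^{-1}w^{-n-\beta}dz .
\]
Therefore $K^{-p}=C_o^{q-p}I^{1-p/q}$, where $1-p/q=(p-1)/(n-1)$. Finally,
\[
\int_{\R^{n-k}}w^{-n-\beta}dy=\pi^{\frac{n-k}2}\,\frac{\Gamma(\frac{k+\beta}2)}{\Gamma(\frac{n+\beta}2)}\,(1+\rho)^{-k-\beta}
\]
and
\[
\int_{\R^k}\frac{dx}{\rho(1+\rho)^{k+\beta}}=\frac{2\pi^{k/2}}{\Gamma(\frac k2)}\,B(k-1,\beta+1).
\]
These two formulas give \eqref{K}.
\end{proof}

\end{document}
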